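\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}

\title[$L^p$ bounds for square functions]{$L^p$ bounds for square functions associated to closed null sets, and a conjecture of Hare and Klemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\mathbb{R}$ be a closed set of measure zero, and let $S_E$ be the Littlewood--Paley square function formed from the intervals complementary to $E$. We prove that either every bi-Lipschitz image of $E$ satisfies the Littlewood--Paley inequality for all $1<p<\infty$, or some bi-Lipschitz image satisfies it only for $p=2$. A splitting number of the dyadic tree of $E$ decides between the two cases. As a corollary, the Littlewood--Paley inequality holds for every partition of the integers into intervals whose lengths form a lacunary sequence, in whatever order they are placed. This was conjectured by Hare and Klemes in 1995.
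\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a nonempty closed subset of $\mathbb{R}$ of measure zero. We call the components of $\mathbb{R}\setminus E$ the \emph{gaps} of $E$. For a gap $\omega$, let $P_\omega$ be the operator with Fourier multiplier $\chi_\omega$, and define the \emph{square function}
$$S_Ef=\Big(\sum_\omega |P_\omega f|^2\Big)^{1/2}.$$
Given $1<p<\infty$, we call $E$ an \emph{$LP(p)$ set} if $\|S_Ef\|_p$ is comparable to $\|f\|_p$ for $f\in L^2(\mathbb{R})\cap L^p(\mathbb{R})$. Every such $E$ is an $LP(2)$ set. The set $\{0\}\cup\{\pm2^k:k\in\mathbb{Z}\}$ is an $LP(p)$ set for all $1<p<\infty$, by the theorem of Littlewood and Paley. The set $\mathbb{Z}$ is an $LP(p)$ set only for $p=2$.

Sj\"ogren and Sj\"olin \cite{SS} proved that lacunary sets of finite order are $LP(p)$ sets for all $1<p<\infty$. The same sets govern maximal operators in the plane. Bateman \cite{Ba} encoded a set of slopes as a subtree of the dyadic tree and tied the directional maximal operator to the \emph{splitting number} of that subtree; see also \cite{HRS,KLP}. Hagelstein and Stokolos \cite{HS}, following Gauvan \cite{Ga}, encoded an arbitrary homothecy invariant convex basis in the plane in the same way. They concluded that its maximal operator is bounded for all $p>1$ or for no finite $p$.

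For square functions, finite order lacunarity is not necessary. Hare and Klemes \cite{HK92,HK95} studied partitions of $\mathbb{Z}$ into intervals $I_j$, numbered by size rather than by position. They proved the Littlewood--Paley inequality for all $1<p<\infty$ when $\#I_{j+1}/\#I_j\to\infty$, and conjectured in \cite{HK95} that
$$\#I_{j+1}/\#I_j\ge\lambda>1$$
is enough. More recently Bakas, Ciccone, Di Plinio, Fraccaroli, Parissis, and Vitturi \cite{BCD} showed that bounds for $S_E$ are governed by a $\Lambda(p)$ condition imposed on $E$ at every scale. That condition is arithmetic in nature. As far as we are aware, it had not been verified for rearranged lacunary partitions, and the conjecture has remained open.

This raises the question of exactly when the metric structure of $E$ alone forces the Littlewood--Paley inequality. We answer it with a variant of the splitting number. For $X\subset\mathbb{R}$ and $l\in\mathbb{Z}$, say that $x\in X$ \emph{splits at level $l$} if it belongs to
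$$D_lX=\{x\in X: 2^l\le|x-y|<2^{l+1}\text{ for some }y\in X\}.$$
The \emph{level splitting number} $\sigma(X)$ is the supremum of those $N\ge0$ for which
$$D_{l_N}\cdots D_{l_2}D_{l_1}X\neq\emptyset\quad\text{for some }l_1<l_2<\dots<l_N .$$
Bateman's number measures the depth of the binary subtrees of a tree. Ours counts only binary subtrees in which all rays split \emph{at the same levels}.

\begin{thm}\label{t1}
Let $E\subset\mathbb{R}$ be a nonempty closed set of measure zero. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] For every bi-Lipschitz map $\Phi:\mathbb{R}\to\mathbb{R}$ and every $1<p<\infty$, the set $\Phi(E)$ is an $LP(p)$ set.
\item[(ii)] There is a bi-Lipschitz map $\Phi:\mathbb{R}\to\mathbb{R}$ such that $\Phi(E)$ is not an $LP(p)$ set for any $p\neq2$.
\end{enumerate}
Alternative \textup{(i)} holds if and only if $\sigma(E)<\infty$.
\end{thm}

When the gaps of $E$ have lacunary lengths, only boundedly many vertices of its tree can split at any one level. This yields the conjecture of Hare and Klemes.

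\begin{cor}\label{c1}
Let $\{I_j\}$ be a partition of $\mathbb{Z}$ into intervals. Suppose that each range $[2^l,2^{l+1})$ contains $\#I_j$ for at most $B$ indices $j$. Then for $1<p<\infty$ and $f\in L^p(\mathbb{T})$,
$$C^{-1}\|f\|_p\le\Big\|\Big(\sum_j\Big|\sum_{n\in I_j}\hat f(n)e^{2\pi inx}\Big|^2\Big)^{1/2}\Big\|_p\le C\|f\|_p,$$
where $C$ depends only on $p$ and $B$. In particular this holds if $\#I_{j+1}/\#I_j\ge\lambda>1$. Likewise, a nonempty closed null set $E\subset\mathbb{R}$ with at most $B$ gap lengths in each range $[2^l,2^{l+1})$ is an $LP(p)$ set for all $1<p<\infty$.
\end{cor}

Note that the corollary applies to any Cantor set obtained by deleting from $[0,1]$ one open interval of each length $2^{-j}$, $j\geq 1$. Such a set has infinite splitting number in Bateman's sense. Note also that Theorem \ref{t1} concerns the whole family of images $\Phi(E)$. It does not decide which individual sets with $\sigma(E)=\infty$ are $LP(p)$ sets.

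The rest of the paper contains the proofs. The plan of encoding the family by a tree and arguing according to whether a splitting number is finite comes from \cite{Ba,HS}. Lineage preserving maps of trees, the sticky maps of those papers, appear here as bi-Lipschitz maps. The main new step is Lemma \ref{l3}, which proves a $\Lambda(q)$ inequality by induction on $\sigma$.

The other steps have precedents. Arithmetic cubes are a known obstruction to the $LP(p)$ property; see \cite{HK89,Le}. Binary subtrees that split at common levels are counted in \cite{PST}, in the spirit of Lemma \ref{l2}. Lemma \ref{l4} is a case of the principle of \cite{BCD}, which we prove by a good-$\lambda$ argument of the type used by Shen \cite{Sh}.

\section{Proof of Theorem \ref{t1}}

We write $e(x)=e^{2\pi ix}$. The dyadic intervals $[n2^k,(n+1)2^k)$ that meet a set $X\subset\mathbb{R}$ form its dyadic tree. We label the vertices of level $k$ by the integers in
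$$X^k=\{\lfloor2^{-k}x\rfloor:x\in X\}.$$
The points of $X$ play the role of rays, and $D_l$ prunes the rays that do not split at level $l$. Note that $D_lX\subset X$, and that $D_lX\subset D_lY$ if $X\subset Y$.

Define $\sigma_k(X)$ as we defined $\sigma(X)$, with the added requirement $l_1\ge k$, and put $\sigma_k(\emptyset)=0$. If $\sigma_k(X)=0$, then all distances in $X$ are less than $2^k$. If $N\ge1$, then directly from the definition,
\begin{equation}\label{drop}
\sigma_k(X)\le N\text{ and }l\ge k\quad\Longrightarrow\quad\sigma_{l+1}(D_lX)\le N-1 .
\end{equation}

We next count splitting vertices. Let $X$ be closed and of measure zero, and let $I$ be a dyadic interval of length $2^l$ meeting $D_lX$. Then the concentric dilate $5I$ contains a segment with endpoints in $X$ and length in $[2^l,2^{l+1})$. Up to a null set, this segment is a union of gaps of $X$ shorter than $2^{l+1}$. The intervals $5I$ overlap at most five times, so
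\begin{equation}\label{gap}
\#(D_lX)^l\le5\cdot2^{-l}\sum_{\omega:\,|\omega|<2^{l+1}}|\omega| ,
\end{equation}
where $\omega$ runs over the gaps of $X$. When we sum over $l$, each bounded gap contributes at most $20$. Hence for finite $X$,
\begin{equation}\label{leaves}
\sum_{l\in\mathbb{Z}}\#(D_lX)^l\le20\,\#X .
\end{equation}

Finally we describe the binary subtrees detected by $\sigma$. Fix integers $l_1,\dots,l_N$ with $l_{j+1}\ge l_j+5$. A \emph{binary set} of depth $0$ is a point. A binary set of depth $j$ with levels $l_1,\dots,l_j$ is a union $Y\cup Y'$ of two binary sets of depth $j-1$ with levels $l_1,\dots,l_{j-1}$, where $Y$ lies to the left of $Y'$ and
$$2^{l_j-1}\le\operatorname{dist}(Y,Y')\le2^{l_j+1}.$$
We call $Y$ and $Y'$ its \emph{halves}. By induction, such a set has $2^j$ points and diameter at most $3\cdot2^{l_j}$.

Every $x\in D_{l_j}\cdots D_{l_1}X$ lies in a binary subset of $X$ of depth $j$. Indeed, there is $y\in D_{l_{j-1}}\cdots D_{l_1}X$ with $2^{l_j}\le|x-y|<2^{l_j+1}$. By induction, $x$ and $y$ lie in binary sets of depth $j-1$, each of diameter at most $3\cdot2^{l_j-5}$, and these serve as the two halves. Omitting some of the operators $D_l$ from a composition only enlarges the resulting set, so we may keep every fifth level. Therefore
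\begin{equation}\label{binary}
\sigma(X)\ge5N\quad\Longrightarrow\quad X\text{ contains a binary set of depth }N .
\end{equation}

\begin{lem}\label{l1}
If $\sigma(E)=\infty$, then alternative \textup{(ii)} holds.
\end{lem}

\begin{proof}
We first find binary sets $Y_N\subset E$ of depth $N=1,2,\dots$ whose convex hulls $H_N$ are pairwise disjoint. Call a subinterval of $[-\infty,\infty]$ \emph{rich} if it contains binary subsets of $E$ of every depth. By \eqref{binary}, the whole line is rich. If a rich interval is cut in two, then one of the parts is rich, because every binary set of positive depth has a half lying on one side of the cut. Repeated bisection gives a point $z\in[-\infty,\infty]$ all of whose neighborhoods are rich.

Suppose $H_1,\dots,H_{N-1}$ have been chosen and avoid $z$. Take an interval neighborhood of $z$ disjoint from them, and a binary subset of $E$ of depth $N+1$ inside it. Let $Y_N$ be a half of this set whose hull avoids $z$. This completes the selection.

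Let $l_1,\dots,l_N$ be the levels of $Y_N$, and choose rationally independent numbers $r_j\in[2^{l_j},2^{l_j+1}]$. The cube
$$\{\epsilon_1r_1+\dots+\epsilon_Nr_N:\epsilon_j\in\{0,1\}\}$$
is a binary set with the same levels. The increasing bijection from $Y_N$ onto this cube therefore changes the length of each bounded gap by a factor in $[1/4,4]$. Extend it linearly across the gaps, and compose with an increasing affine map so that $H_N$ is mapped onto itself. The resulting map has slopes in $[1/16,16]$.

Let $\Phi$ agree with this map on each $H_N$, and with the identity elsewhere. Then $\Phi$ is bi-Lipschitz. For every $N$, the closed null set $E'=\Phi(E)$ contains a cube
$$Q=\{c+\epsilon_1\rho_1+\dots+\epsilon_N\rho_N:\epsilon_j\in\{0,1\}\}$$
with $2^N$ points and rationally independent $\rho_j$.

Since $E'$ is null, we can choose $\delta>0$, smaller than every distance in $Q$, such that $Q+\delta$ misses $E'$. Consecutive points of $Q+\delta$ are separated by a point of $Q\subset E'$, so they lie in different gaps of $E'$. Fix a nonzero Schwartz function $\phi$ with compactly supported Fourier transform, and set
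$$f_\eta(x)=\phi(\eta x)\sum_{\xi\in Q+\delta}e(\xi x).$$
For small $\eta>0$ we have $S_{E'}f_\eta(x)=2^{N/2}|\phi(\eta x)|$. Also
$$|f_\eta(x)|=|\phi(\eta x)|\prod_{j=1}^N|1+e(\rho_jx)|.$$
By Weyl's equidistribution theorem,
$$\lim_{\eta\to0}\frac{\|f_\eta\|_p}{\|S_{E'}f_\eta\|_p}=\bigg(\frac{\|1+e(\cdot)\|_{L^p[0,1]}}{\|1+e(\cdot)\|_{L^2[0,1]}}\bigg)^N .$$
As $N\to\infty$, this tends to $\infty$ if $p>2$ and to $0$ if $p<2$. Hence $E'$ is not an $LP(p)$ set for any $p\ne2$.
\end{proof}

\begin{lem}\label{l2}
If $\sigma(E)<\infty$ and $\Phi$ is bi-Lipschitz, then $\sigma(\Phi(E))<\infty$.
\end{lem}

\begin{proof}
Call a set $r$-\emph{separated} if its distinct points are at distance at least $r$. Let $X$ be a finite $2^k$-separated set with $\sigma_k(X)\le N$. Suppose that the distances between its distinct points lie in at most $n$ of the ranges $[2^l,2^{l+1})$. We claim that
\begin{equation}\label{poly}
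\#X\le(2n+1)^N .
\end{equation}

This is clear for $N=0$. For $N\ge1$, sort the points of $X$ other than the leftmost according to the range $[2^l,2^{l+1})$ containing the distance to their left neighbor. Here $l\ge k$. The points with a given $l$ lie in $D_lX$ and are $2^l$-separated. Taking alternate points divides them into two $2^{l+1}$-separated sets. By \eqref{drop} and induction,
$$\#X\le1+2n(2n+1)^{N-1}\le(2n+1)^N,$$
which proves \eqref{poly}.

Now suppose $\Phi(E)$ contains a binary set of depth $M$ with levels $l_1,\dots,l_M$. Its distances lie in $\bigcup_j[2^{l_j-1},3\cdot2^{l_j}]$. Its preimage thus consists of $2^M$ points of $E$ whose distances lie in at most $C_\Phi M$ dyadic ranges. By \eqref{poly},
$$2^M\le(2C_\Phi M+1)^{\sigma(E)}.$$
So $M$ is bounded, and \eqref{binary} gives $\sigma(\Phi(E))<\infty$.
\end{proof}

For a finitely supported function $a$ on $\mathbb{Z}$, write $\hat a(x)=\sum_na(n)e(nx)$. For $Z\subset\mathbb{Z}$, let $\Lambda_q(Z)$ be the least constant such that
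$$\|\hat a\|_{L^q[0,1]}\le\Lambda_q(Z)\|a\|_{\ell^2}$$
for all such $a$ supported in $Z$.

\begin{lem}\label{l3}
Let $q=2m\ge4$ be an even integer. If $\sigma_k(X)\le N$, then $\Lambda_q(X^k)\le C(q,N)$.
\end{lem}

\begin{proof}
We use induction on $N$. If $N=0$, then $X^k$ has at most two elements. Let $N\ge1$, and assume the lemma holds for $N-1$ with constant $A$. We may suppose that $X$ is finite and nonempty, so that
$$1\le\Lambda^*:=\sup_{h\ge k}\Lambda_q(X^h)<\infty .$$
We will show that
\begin{equation}\label{goal}
\Lambda_q(X^h)^q\le C_q\big(1+A^2(\Lambda^*)^{q-2}\big)\qquad(h\ge k).
\end{equation}
Taking the supremum over $h$ then gives $(\Lambda^*)^2\le C_q(1+A^2)$, which completes the induction.

After a dyadic dilation, it suffices to prove \eqref{goal} for $X^0$, assuming $\sigma_0(X)\le N$ and $\Lambda_q(X^h)\le\Lambda^*$ for all $h\ge0$.

Let $a$ be supported in $X^0$. Since $q$ is even, we may assume $a\ge0$. At the cost of a factor $2$ in the norm, we may also assume that all integers in the support of $a$ have the same parity. For each $n\in X^0$ choose $x_n\in X\cap[n,n+1)$, and for $t>0$ put
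$$X_t=\{x_n:a(n)>t\}.$$
For $\mathbf{n}\in\mathbb{Z}^q$ write $s(\mathbf{n})=n_1+\dots+n_m-n_{m+1}-\dots-n_q$. For $\mathbf{t}\in(0,\infty)^q$ let
$$\Sigma_{\mathbf{t}}=\{\mathbf{n}\in X_{t_1}^0\times\dots\times X_{t_q}^0:s(\mathbf{n})=0\}.$$
Then
\begin{equation}\label{cake}
\|\hat a\|_q^q=\sum_{s(\mathbf{n})=0}a(n_1)\cdots a(n_q)=\int_{(0,\infty)^q}\#\Sigma_{\mathbf{t}}\,d\mathbf{t}.
\end{equation}

We count $\Sigma_{\mathbf{t}}$ by observing that \emph{two different solutions must split in two different coordinates at nearly the same level}. List the elements of $\Sigma_{\mathbf{t}}$ in any order. For each $\mathbf{n}$ other than the first, let $\mathbf{n}'$ be an earlier element nearest to $\mathbf{n}$ in the maximum norm. Say that $\mathbf{n}$ has \emph{type} $h$ if
$$2^h\le|\mathbf{n}-\mathbf{n}'|_\infty<2^{h+1}.$$
By the parity assumption, $h\ge1$. Two elements of type $h$ are at distance at least $2^h$, since one of them precedes the other. So a dyadic cube of side $2^{h+1}$ contains at most $2^q$ elements of type $h$.

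Let $\mathbf{n}$ have type $h$. One coordinate of $\mathbf{n}-\mathbf{n}'$ has absolute value at least $2^h$. Since $s(\mathbf{n}-\mathbf{n}')=0$, another has absolute value at least $2^h/(q-1)$. So there are two indices $i$ for which
$$\max(2,2^h/q)\le|n_i-n_i'|\le2^{h+1}-1 .$$
For these indices,
$$\max(1,2^{h-1}/q)\le|x_{n_i}-x_{n_i'}|<2^{h+1}.$$
Fix an integer $r$ with $2^r\ge2q$, and let $J_h=\{l\ge0:h-r\le l\le h\}$. We conclude that for two indices $i$ we have $x_{n_i}\in D_lX_{t_i}$ for some $l\in J_h$.

The dyadic cube of side $2^{h+1}$ containing $\mathbf{n}$ has label $\nu\in\mathbb{Z}^q$, where
$$\nu_i=\lfloor2^{-h-1}n_i\rfloor=\lfloor2^{-h-1}x_{n_i}\rfloor .$$
The equation $s(\mathbf{n})=0$ gives $|s(\nu)|<m$. It follows that $\#\Sigma_{\mathbf{t}}$ is at most $\mathbf{1}[\Sigma_{\mathbf{t}}\neq\emptyset]$ plus
$$2^q\sum_{h\ge1}\sum_{i<j}\sum_{l,l'\in J_h}\sum_{|s(\nu)|<m}\mathbf{1}\big[\nu_i\in(D_lX_{t_i})^{h+1}\big]\,\mathbf{1}\big[\nu_j\in(D_{l'}X_{t_j})^{h+1}\big]\prod_{u\ne i,j}\mathbf{1}\big[\nu_u\in X_{t_u}^{h+1}\big].$$

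Each factor in this sum involves only one of the variables $t_1,\dots,t_q$. For $n\in\mathbb{Z}$ define
$$\alpha_h(n)=\big|\{t>0:n\in X_t^{h+1}\}\big|,\qquad\beta_{h,l}(n)=\big|\{t>0:n\in(D_lX_t)^{h+1}\}\big|,$$
and let $\beta_h=\sum_{l\in J_h}\beta_{h,l}$. Integrating in $\mathbf{t}$ and using \eqref{cake}, we get
$$\|\hat a\|_q^q\le\|a\|_\infty^q+2^q\sum_{h\ge1}\sum_{i<j}\sum_{|s(\nu)|<m}\beta_h(\nu_i)\beta_h(\nu_j)\prod_{u\ne i,j}\alpha_h(\nu_u).$$
For each of the fewer than $q$ values of $s(\nu)$, the inner sum is a Fourier coefficient of a product of $q$ trigonometric polynomials. H\"older's inequality gives
\begin{equation}\label{holder}
\|\hat a\|_q^q\le\|a\|_2^q+C_q\sum_{h\ge1}\|\hat\beta_h\|_q^2\,\|\hat\alpha_h\|_q^{q-2}.
\end{equation}

The sets $X_t$ decrease as $t$ increases. Hence the sets of $t$ defining $\alpha_h(n)$ and $\beta_{h,l}(n)$ are initial intervals of $(0,\infty)$. Therefore
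$$\|\alpha_h\|_2^2=\int_0^\infty2t\,\#X_t^{h+1}\,dt\le\int_0^\infty2t\,\#X_t\,dt=\|a\|_2^2 .$$
Since $\alpha_h$ is supported in $X^{h+1}$, we get $\|\hat\alpha_h\|_q\le\Lambda^*\|a\|_2$.

Similarly, for $l\in J_h$,
$$\|\beta_{h,l}\|_2^2=\int_0^\infty2t\,\#(D_lX_t)^{h+1}\,dt\le\int_0^\infty2t\,\#(D_lX_t)^l\,dt .$$
Each $l$ lies in at most $r+1$ of the sets $J_h$, so \eqref{leaves} yields
$$\sum_{h\ge1}\sum_{l\in J_h}\|\beta_{h,l}\|_2^2\le20(r+1)\|a\|_2^2 .$$
Now $\beta_{h,l}$ is supported in $(D_lX)^{h+1}$, and by \eqref{drop},
$$\sigma_{h+1}(D_lX)\le\sigma_{l+1}(D_lX)\le N-1 .$$
The induction hypothesis gives $\|\hat\beta_{h,l}\|_q\le A\|\beta_{h,l}\|_2$. By the Cauchy--Schwarz inequality,
$$\sum_{h\ge1}\|\hat\beta_h\|_q^2\le20(r+1)^2A^2\|a\|_2^2 .$$
Inserting these bounds in \eqref{holder} proves \eqref{goal}.
\end{proof}

\begin{lem}\label{l4}
Suppose $\sigma(E)\le N$, and let $\mu=\sum_\omega\epsilon_\omega\chi_\omega$, where $\omega$ runs over the gaps of $E$ and $\epsilon_\omega=\pm1$. For $1<p<\infty$, the operator $T$ with Fourier multiplier $\mu$ is bounded on $L^p(\mathbb{R})$, with norm at most $C(p,N)$. Consequently $E$ is an $LP(p)$ set.
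\end{lem}

\begin{proof}
By duality and Plancherel's theorem, we may assume $p>2$. Fix an even integer $q>p$. Below, $C$ depends only on $p$, $q$, and $N$. By density we may assume $\hat f\in C_c^\infty(\mathbb{R})$, so that $Tf$ is continuous and belongs to $L^2\cap L^\infty$.

Let $M$ be the uncentered Hardy--Littlewood maximal operator. For an interval $R$ with center $c$ and a function $F\ge0$, put
$$\langle F\rangle_R=\frac1{|R|}\int_{\mathbb{R}}\frac{F(x)}{1+|x-c|^2/|R|^2}\,dx .$$
Then $\langle F\rangle_R\le C\,MF(z)$ for every $z\in3R$.

Fix $\psi\in C_c^\infty(-1,1)$ with integral $1$, and set $\psi_k(\xi)=2^{-k}\psi(2^{-k}\xi)$. Let $T_k$ be the operator with multiplier $\mu*\psi_k$, and let $g_k=Tf-T_kf$. We claim that if $|R|=2^{-k}$, then
\begin{equation}\label{local}
\langle|T_kf|^2\rangle_R\le C\langle|f|^2\rangle_R,\qquad\Big(\frac1{|R|}\int_R|g_k|^q\Big)^{2/q}\le C\langle|g_k|^2\rangle_R .
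\end{equation}
By translation and dyadic dilation, we may take $k=0$ and $R=[0,1]$.

The function $\mu*\psi_0$ and its derivative are bounded by an absolute constant. By Plancherel's theorem, $T_0$ and its adjoint are bounded on $L^2((1+x^2)\,dx)$. By duality, $T_0$ is bounded on $L^2((1+x^2)^{-1}dx)$. This is the first inequality in \eqref{local}.

For the second, note that $\mu$ is constant on each gap. So $\mu-\mu*\psi_0$ vanishes at all points at distance at least $1$ from $E$. Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[0,1]$ and $\hat\phi$ supported in $[-1,1]$, and put $G=\phi g_0$. Then $\hat G$ is compactly supported in $Z+[0,1)$, where $Z=E^0+\{-2,\dots,2\}$. Lemma \ref{l3} gives $\Lambda_q(Z)\le5\Lambda_q(E^0)\le C$. We have
$$G(x)=\int_0^1e(\theta x)\sum_{n\in Z}\hat G(n+\theta)e(nx)\,d\theta ,$$
so Minkowski's inequality yields
$$\|g_0\|_{L^q[0,1]}\le C\int_0^1\Big(\sum_n|\hat G(n+\theta)|^2\Big)^{1/2}d\theta\le C\|G\|_2\le C\langle|g_0|^2\rangle_R^{1/2}.$$
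This proves \eqref{local}.

Now let $F=|Tf|^2$, and let $\lambda>0$, $K\ge1$, and $0<\gamma\le1$. The open set $\{MF>\lambda\}$ has finite measure and contains $\{F>K\lambda\}$. It is the disjoint union of the maximal dyadic intervals $R$ that it contains. For each of these, $3R$ meets its complement, so $\langle F\rangle_R\le C\lambda$.

Suppose such an $R$, of length $2^{-k}$, contains a point at which $M(|f|^2)\le\gamma\lambda$. The first inequality in \eqref{local} gives $\langle|T_kf|^2\rangle_R\le C\gamma\lambda$, and hence $\langle|g_k|^2\rangle_R\le C\lambda$. Where $F>K\lambda$, one of $|T_kf|^2$ and $|g_k|^2$ exceeds $K\lambda/4$. Chebyshev's inequality and the second inequality in \eqref{local} therefore give
$$|\{x\in R:F(x)>K\lambda\}|\le C(\gamma+K^{-q/2})|R| .$$
Taking $\gamma=K^{-q/2}$ and summing over $R$, we obtain
$$|\{F>K\lambda\}|\le CK^{-q/2}|\{MF>\lambda\}|+|\{M(|f|^2)>\gamma\lambda\}| .$$
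Multiply by $\lambda^{p/2-1}$ and integrate in $\lambda$. Since $M$ is bounded on $L^{p/2}$,
$$K^{-p/2}\|Tf\|_p^p\le CK^{-q/2}\|Tf\|_p^p+C\gamma^{-p/2}\|f\|_p^p .$$
We have $q>p$ and $\|Tf\|_p<\infty$. So for a large fixed $K$, the first term on the right can be absorbed. This proves the bound for $T$.

Averaging over the signs, Khintchine's inequality gives $\|S_Ef\|_p\le C\|f\|_p$ for all $1<p<\infty$. Since $E$ is null,
$$\Big|\int f\bar g\Big|=\Big|\sum_\omega\int P_\omega f\,\overline{P_\omega g}\Big|\le\|S_Ef\|_p\|S_Eg\|_{p'}\le C\|S_Ef\|_p\|g\|_{p'}$$
for $g\in L^2\cap L^{p'}$. The reverse inequality follows.
\end{proof}

If $\sigma(E)=\infty$, Lemma \ref{l1} gives (ii). If $\sigma(E)<\infty$, then by Lemma \ref{l2} every bi-Lipschitz image of $E$ is a closed null set with finite level splitting number, and Lemma \ref{l4} gives (i). The two alternatives exclude each other, so Theorem \ref{t1} is proved.\qed

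\section{Proof of Corollary \ref{c1}}

Let $E$ be a closed null set with at most $B$ gap lengths in each range $[2^l,2^{l+1})$. The gaps shorter than $2^{l+1}$ have total length at most $4B\cdot2^l$. So \eqref{gap} gives
$$\#(D_lE)^l\le20B\qquad(l\in\mathbb{Z}).$$

Suppose $x\in D_{l_N}\cdots D_{l_1}E$ with $l_1<\dots<l_N$. For each $j=2,\dots,N$ there is $y_j\in D_{l_1}E$ with $2^{l_j}\le|x-y_j|<2^{l_j+1}$. If $j'\ge j+2$, then $|y_j-y_{j'}|>2^{l_1}$. Thus a dyadic interval of length $2^{l_1}$ contains at most two of the $y_j$, and $N-1\le40B$. We conclude that
$$\sigma(E)\le40B+1,$$
and Lemma \ref{l4} proves the assertion on $\mathbb{R}$.

Now let $\{I_j\}$ be a partition of $\mathbb{Z}$ as in the corollary. We may assume that it has more than one member. Let $E$ consist of the points $n+\frac12$ for which $n$ and $n+1$ lie in different members. Each gap of $E$ contains exactly one $I_j$ and has length $\#I_j$, so $\sigma(E)\le40B+1$. By Lemma \ref{l4}, every function $\sum_\omega\epsilon_\omega\chi_\omega$ is a multiplier of $L^p(\mathbb{R})$ with norm at most $C(p,B)$. It is also continuous at each integer.

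De Leeuw's theorem \cite{dL} states that if a multiplier of $L^p(\mathbb{R})$ is continuous at each integer, then its restriction to $\mathbb{Z}$ is a multiplier of $L^p(\mathbb{T})$ with no larger norm. Hence the sequences $\sum_j\epsilon_j\chi_{I_j}$ are uniformly bounded multipliers of $L^p(\mathbb{T})$. Khintchine's inequality and duality give the two inequalities of the corollary, as at the end of Lemma \ref{l4}.

Finally, if $\#I_{j+1}/\#I_j\ge\lambda>1$, then the hypothesis holds with $B=1+\log2/\log\lambda$.\qed

\end{document}
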